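\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Res}{{\mathcal R}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Invariant Cones and Layered Ising Models]{Invariant Cones for Positive Cocycles and Applications to the Magnetization of Layered Ising Models}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the quantum Ising chain with arbitrary positive couplings, and the equivalent planar Ising model with diagonal layers. The local magnetization is written as a determinant that depends monotonically on two Weyl functions, and these functions are located by invariant cones. There are two applications. First, the model is magnetized if and only if an explicit electrical network is transient, which answers a question of Chelkak, Hongler, and Mahfouf. Second, we prove Luck's prediction that aperiodic couplings with bounded fluctuations, of any strength, leave the magnetization exponent equal to $1/8$. This covers the Fibonacci and Thue--Morse chains. We also give limit-periodic couplings for which the magnetization jumps at the critical point.
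\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

This paper treats two questions about Ising models whose couplings vary in one direction. For which couplings is there spontaneous magnetization? And if the couplings are aperiodic, does the magnetization still vanish with the Onsager--Yang exponent $1/8$? Both questions will be reduced to finding the invariant directions of a one-parameter family of cocycles.

We begin with the models. Let $J_j, h_j > 0$ for $j \in \Z$. For integers $a<b$, the transverse-field Ising chain with plus boundary conditions has the Hamiltonian
$$
H = - \sum_{j=a}^{b-1} J_j \sigma^z_j \sigma^z_{j+1} - \sum_{j=a+1}^{b-1} h_j \sigma^x_j, \qquad \sigma^z_a = \sigma^z_b = 1 .
$$
Write $M_j^{a,b}$ for the expectation of $\sigma^z_j$ in its unique ground state. By the Griffiths inequalities, $M_j^{a,b}$ increases with each $J_k$, decreases with each $h_k$, and decreases as the interval grows. Its limit $M_j$ as $a \to -\infty$, $b \to \infty$ is the \emph{spontaneous magnetization} at $j$. We write $M_j^{a,b}(\varepsilon)$ and $M_j(\varepsilon)$ when all $J_k$ are multiplied by $e^\varepsilon$.

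The same numbers describe a classical model. Rotate the square lattice by $\pi/4$, and give every edge between columns $l-1$ and $l$ the coupling $E_l>0$. At inverse temperature $\beta$, define $\theta_l \in (0,\pi/2)$ by $\cos\theta_l = \tanh 2\beta E_l$, and put
\begin{equation}\label{e.zigzag}
J_j = \cos\theta_{2j+1}\cos\theta_{2j+2}, \qquad h_j = \sin\theta_{2j}\sin\theta_{2j+1}.
\end{equation}
By a theorem of Chelkak, Hongler, and Mahfouf \cite{CHM}, recalled in Section~\ref{s.general}, $M_j$ is the magnetization of column $2j$ in the plus state of this \emph{zig-zag layered model}.

For constant couplings $J>h$, the formula of Onsager, Yang, and Pfeuty \cite{P70, Y52} reads
\begin{equation}\label{e.yang}
M_j = (1-h^2/J^2)^{1/8}.
\end{equation}
For variable couplings, Pfeuty's rule \cite{P79} places the transition where the geometric means of $J$ and $h$ agree. This rule does not decide what happens at the transition, nor for sequences that have no means. In \cite[Section~1]{CHM} it is asked for necessary and sufficient conditions under which the magnetization of a layered half-plane tends to zero far from the boundary.

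Our answer is electrical. Define $s_j, r_j > 0$ by
\begin{equation}\label{e.sr}
s_0 = 1, \qquad s_j r_j = J_j^{-2}, \qquad r_{j-1}s_j = h_j^{-2},
\end{equation}
so that $s_{j+1}/s_j = (J_j/h_{j+1})^2$. Given $j$, consider the quadrant $\{(i,k) \in \Z^2 : i<j\le k\}$. Give the edge from $(i,k)$ to $(i-1,k)$ the conductance $s_k/s_i$, and the edge from $(i,k)$ to $(i,k+1)$ the conductance $r_i/r_k$. Let $\Res_j \in (0,\infty]$ be the effective resistance between the corner $(j-1,j)$ and infinity; see \cite{LP} for the terminology.

\begin{theorem}\label{t.criterion}
For all positive couplings,
$$
\exp\big(-\tfrac12 \Res_j(1+\Res_j)\big) \le M_j \le (4/\Res_j)^{1/3}.
$$
In particular, $M_j>0$ if and only if the network is transient.
\end{theorem}

The half-plane version, which settles the question from \cite{CHM}, is Corollary~\ref{c.chm}.

\bigskip

In Section~\ref{s.aperiodic} we turn to aperiodic couplings. Luck's criterion \cite{L93} predicts that the critical exponents are those of the homogeneous chain when the partial sums of $\log(J_j/h_j)$ are bounded, and that they change when these sums grow like a power. Tracy \cite{T88} had shown that the specific heat of a Fibonacci-layered model keeps its logarithmic singularity. The low-lying spectrum and the boundary magnetization of substitution chains are analyzed in \cite{HGB, TIB}. Gallone and Mastropietro \cite{GM} proved the prediction for the specific heat and the energy correlations under weak quasi-periodic modulation, which need not be layered.

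All of these quantities involve a bounded number of fermion operators, whereas a bulk spin involves infinitely many. We know of no earlier proof of the prediction for the bulk magnetization of an aperiodic model, apart from Baxter's $Z$-invariant models \cite{B78}, where the magnetization is exactly that of a homogeneous model. We prove it with no smallness assumption.

\begin{theorem}\label{t.luck}
Let $(J_j,h_j)$ be obtained by sampling a continuous function with values in $(0,\infty)^2$ along an orbit of a minimal, uniquely ergodic homeomorphism of a compact metric space. Suppose that $\sum_{j=0}^n \log(J_j/h_j)$ is bounded in $n$. Then $M_j(\varepsilon)=0$ for $\varepsilon \le 0$, and
$$
M_j(\varepsilon) = \varepsilon^{1/8+o(1)} \quad \text{as } \varepsilon \downarrow 0,
$$
uniformly in $j$. For the Fibonacci and Thue--Morse chains, and for smooth quasi-periodic couplings with Diophantine frequency, one has more precisely
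$$
C^{-1}\varepsilon^{1/8} \le M_j(\varepsilon) \le C\varepsilon^{1/8} \qquad (j \in \Z,\ 0<\varepsilon\le 1).
$$
\end{theorem}

In the opposite direction, Theorem~\ref{t.large} shows that downward fluctuations of power size exclude every power law that is uniform in $j$. Unbounded fluctuations can even make the transition discontinuous.

\begin{theorem}\label{t.jump}
There is a limit-periodic sequence $\{J_j\}$, arbitrarily close to $1$, with the following property for $h_j \equiv 1$. One has $M_j(\varepsilon)=0$ for all $j$ and all $\varepsilon<0$, while $M_j(0) \ge c > 0$ on a set of sites of density $1/2$.
\end{theorem}

We do not determine the exponent in Luck's marginal case of logarithmic fluctuations. Nor do we treat planar models whose layers are parallel to a lattice axis. For independent random layers, see \cite{F95, MW68}.

\bigskip

Our use of invariant cones parallels the work of Damanik, Fillman, Lukic, and Yessen \cite{DFLY} on the classical Ising chain. They pass from the Ising model to a spectral problem, and then exhibit one cone that is preserved by all the Szeg\H{o} matrices involved, in whatever order the couplings occur. This excludes a phase transition for every bounded sequence of ferromagnetic couplings. In two dimensions, the corresponding matrices depend on a frequency $\omega>0$, and the transition is decided by the limit $\omega \to 0$. In Section~\ref{s.cones} we show that, for aperiodic couplings, the invariant cone can be narrowed to a single direction in this limit. In Section~\ref{s.general} we show that the magnetization is a monotone and stable function of these directions. Together, the two facts allow a direct comparison with \eqref{e.yang}.

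\section{Invariant Cones for Transfer Matrices with Positive Entries}\label{s.cones}

\begin{defi}
For $\omega, s, r>0$ and $\varepsilon \ge 0$, let
$$
T(s,r) = \begin{pmatrix} 1 & \omega r \\ \omega s & e^{2\varepsilon}+\omega^2 rs \end{pmatrix}.
$$
This matrix acts on the ray through $(x,1)$, $x \ge 0$, by the increasing map
\begin{equation}\label{e.mobius}
T(s,r)\cdot x = \Big( \omega s + \frac{e^{2\varepsilon}}{\omega r + x} \Big)^{-1}.
\end{equation}
\end{defi}

Fix $\Lambda \ge 1$. In this section, $s$, $r$, $\bar s$, $\bar r$ lie in $[\Lambda^{-1},\Lambda]$, and all constants depend only on $\Lambda$. Put $x_* = \sqrt{\bar r/\bar s}$. The next lemma plays the role of \cite[Lemma~2.2]{DFLY}.

\begin{lemma}\label{l.cone}
\begin{enumerate}
\item[{\rm (a)}] Every $T(s,r)$ maps the cone $0 \le x \le \Lambda$ into itself.
\item[{\rm (b)}] There are $c,C>0$ with the following property. Let $F$ be a product of $L$ matrices $T(s_j,r_j)$ such that the averages of the $s_j$ and of the $r_j$ are within $\eta$ of $\bar s$ and $\bar r$, respectively. If $\varepsilon \le \omega$, $\omega L \le c$, and $0\le x\le\Lambda$, then
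$$
|F\cdot x - x_*| \le (1-c\,\omega L)\,|x-x_*| + C\omega L\,(\eta+\omega L+\varepsilon/\omega).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{e.mobius}, $T(s,r)\cdot x \le \Lambda/(\omega + (1+\omega)^{-1}) \le \Lambda$.

(b) Put $\kappa = \eta+\omega L+\varepsilon/\omega$. Each factor has the form $1+X_j$, where
$$
X_j = \omega\begin{pmatrix} 0 & r_j \\ s_j & 0\end{pmatrix} + O(\varepsilon+\omega^2) = O(\omega).
$$
Hence
$$
F = 1+\sum_j X_j + O(\omega^2L^2) = 1 + \omega L \begin{pmatrix} 0 & \bar r \\ \bar s & 0 \end{pmatrix} + O(\omega L\kappa).
$$
The lower right entry of $F$ is at least $1$, so for $0\le x\le \Lambda$ this gives
$$
F\cdot x = x + \omega L(\bar r - \bar s x^2) + O(\omega L \kappa).
$$
Now $\bar r - \bar s x^2 = -\bar s(x+x_*)(x-x_*)$, and $\Lambda^{-2} \le \bar s(x+x_*) \le 2\Lambda^2$. The claim follows with $c = 1/(2\Lambda^2)$.
\end{proof}

Iteration pins down the direction selected by a long product.

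\begin{theorem}\label{t.cone}
Let $m(\omega) = T(s_0,r_0)\cdots T(s_{n-1},r_{n-1})\cdot 0$ and $\delta = \varepsilon+1/n$. Then
\begin{equation}\label{e.crude}
m(\omega) \le 2\Lambda \min\{1,\ \omega/\delta,\ 1/\omega\}.
\end{equation}
If the averages of $s_j$ and $r_j$ over any $L$ consecutive indices are within $\eta(L)$ of $\bar s$ and $\bar r$, then
\begin{equation}\label{e.fine}
|m(\omega)-x_*| \le C\big(\eta(L)+\omega L+\delta/\omega\big).
\end{equation}
\end{theorem}

\begin{proof}
We have $m \le \Lambda$ by Lemma~\ref{l.cone}(a), and $m \le \Lambda/\omega$ by \eqref{e.mobius}. Also $T(s,r)\cdot x \le e^{-2\varepsilon}(\omega\Lambda+x)$, whence
$$
m \le \omega\Lambda\sum_{k=1}^n e^{-2\varepsilon k} \le \omega\Lambda\min\{n,1/\varepsilon\} \le 2\Lambda\omega/\delta .
$$
This proves \eqref{e.crude}, which implies \eqref{e.fine} if $\varepsilon>\omega$ or $\omega L>c$. Otherwise, group the factors from the left into $\lfloor n/L\rfloor$ blocks of length $L$. The remaining factors send $0$ into $[0,\Lambda]$. Applying Lemma~\ref{l.cone}(b) to each block, we get
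$$
|m-x_*| \le \Lambda(1-c\,\omega L)^{\lfloor n/L\rfloor} + C\big(\eta(L)+\omega L+\varepsilon/\omega\big).
$$
The first term is at most $Ce^{-c\omega n} \le C'/(\omega n)$.
\end{proof}

\section{The Magnetization of a General Layered Model}\label{s.general}

Cutting the chain at a site leaves two half-chains, each with a spectral measure. It is useful to regard the magnetization as a function of two arbitrary measures.

\begin{defi}
Let $\nu_\pm$ be nonzero, finitely supported, positive measures on $(0,\infty)$. Let $D_\pm$ be the diagonal matrices listing their atoms. Let $u$ and $v$ be the vectors listing the square roots of the masses of $\nu_-$ and $\nu_+$, respectively. Set
$$
B = \begin{pmatrix} D_- & uv^T \\ 0 & D_+\end{pmatrix}, \qquad G = B(B^TB)^{-1/2}, \qquad \M(\nu_-,\nu_+) = \det G_{--},
$$
where the subscript $--$ denotes the upper left block. We also write
$$
m_\pm(\omega) = \int \frac{\omega \, d\nu_\pm(t)}{t^2+\omega^2}, \qquad q = m_-m_+, \qquad Q = \sup_{\omega>0} q(\omega),
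$$
$$
\Res = \iint \frac{d\nu_-(t)\,d\nu_+(t')}{t^2+t'^2}.
$$
\end{defi}

Let $\Res_j^{a,b}$ be the resistance, in the network of Section~\ref{s.intro}, between $(j-1,j)$ and the set $\{i=a-1\}\cup\{k=b\}$.

\begin{lemma}\label{l.fermion}
For $a<j<b$ and $\varepsilon \ge 0$, there are measures $\nu_\pm$ such that $M_j^{a,b}(\varepsilon) = \M(\nu_-,\nu_+)$ and
\begin{equation}\label{e.weyl}
\begin{aligned}
m_+ &= T(s_j,r_j)\cdots T(s_{b-1},r_{b-1})\cdot 0, \\
m_- &= T(r_{j-1},s_{j-1})\cdots T(r_a,s_a)\cdot 0 .
\end{aligned}
\end{equation}
If $\varepsilon=0$, then $\Res = \Res_j^{a,b}$.
\end{lemma}

\begin{proof}
Assume first that $\varepsilon=0$. We start with the standard free fermion solution \cite{LSM}. Put $\tau^z_k = \sigma^z_k\sigma^z_{k+1}$ for $a\le k<b$. The state space becomes the sector $\prod\tau^z_k=1$ of a chain of $b-a$ spins, with $\sigma^x_k = \tau^x_{k-1}\tau^x_k$ and $\sigma^z_j = \prod_{k<j}\tau^z_k$. The Majorana operators $c_k = \tau^x_k\prod_{l<k}\tau^z_l$ and $d_k = \tau^y_k\prod_{l<k}\tau^z_l$ satisfy $\tau^z_k = -ic_kd_k$, and
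\begin{equation}\label{e.bidiag}
H = \sum_{k,l}\B_{kl}\, ic_ld_k, \qquad \B_{kk} = J_k, \quad \B_{k-1,k} = -h_k,
\end{equation}
all other entries of $\B$ being zero.

The singular value decomposition of $\B$ diagonalizes $H$. In the ground state on the full space, $\langle c_kc_l\rangle = \langle d_kd_l\rangle = \delta_{kl}$ and $\langle -ic_ld_k\rangle = \mathcal G_{kl}$, where $\mathcal G = \B(\B^T\B)^{-1/2}$. By Wick's theorem, $\langle\prod_{k\in I}\tau^z_k\rangle$ is the principal minor of $\mathcal G$ on $I$. Since $\det\mathcal G=1$, this state lies in the correct sector. Hence $M_j^{a,b}$ is the minor on $[a,j)$.

Let $\B_\pm = U_\pm D_\pm V_\pm^T$ be singular value decompositions of the diagonal blocks of $\B$ on $[a,j)$ and $[j,b)$. Since $h_j^{-2} = r_{j-1}s_j$, the corresponding changes of basis turn $\B$ into $B$, with
$$
u = -r_{j-1}^{-1/2}\,U_-^Te_{j-1}, \qquad v = s_j^{-1/2}\,V_+^Te_j .
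$$
The matrices $\B_-\B_-^T$ and $\B_+^T\B_+$ are Jacobi matrices. Their eigenvalues are therefore simple, and $u$, $v$ have no zero entries. We make these entries positive by changing the signs of pairs of singular vectors. As $\det U_-\det V_- = 1$, we obtain $M_j^{a,b} = \M(\nu_-,\nu_+)$.

Next we write both halves as Stieltjes strings; compare \cite{KK}. For $x_k = \sqrt{s_k}f_k$ and $y_i = \sqrt{r_i}\,g_i$, with $f_b = g_{a-1} = 0$, the relations \eqref{e.sr} give
\begin{equation}\label{e.forms}
\|\B_+x\|^2 = \sum_{k=j}^{b-1}\frac{(f_k-f_{k+1})^2}{r_k}, \qquad \|\B_-^Ty\|^2 = \sum_{i=a}^{j-1}\frac{(g_i-g_{i-1})^2}{s_i}.
\end{equation}
For a positive definite matrix $X$, we have $\langle e,X^{-1}e\rangle^{-1} = \min\{\langle x,Xx\rangle : \langle e,x\rangle=1\}$. Thus $\omega/m_+$ is the minimum of $\|\B_+x\|^2+\omega^2\sum s_kf_k^2$ subject to $f_j=1$. Minimizing over one variable at a time, starting from the right, gives the first line of \eqref{e.weyl}. The second line follows in the same way.

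We also have
$$
\Res = \langle u\otimes v,\ (D_-^2\otimes 1+1\otimes D_+^2)^{-1}\,u\otimes v\rangle .
$$
By \eqref{e.forms}, the form of $\B_-\B_-^T\otimes1+1\otimes\B_+^T\B_+$ at the vector $\sqrt{r_is_k}\,F(i,k)$ is the Dirichlet energy of $F$ in the network. So the same variational formula identifies $1/\Res$ with the effective conductance.

Finally, the normalization $s_0=1$ was not used. For $\varepsilon>0$ we may therefore apply the above with $e^{2\varepsilon(k-j)}s_k$ and $e^{-2\varepsilon(k-j+1)}r_k$ in place of $s_k$ and $r_k$. Cancelling the exponentials in the continued fractions leaves the factors $e^{2\varepsilon}$ of \eqref{e.mobius}.
\end{proof}

The following formula is the main tool. Its point is that $\nu_+$ enters only through the scalar weight $q/(1+q)$.

\begin{theorem}\label{t.det}
We have $\M(\nu_-,\nu_+) = \det(1-K)$, where
$$
K = \int_0^\infty \frac{q(\omega)}{1+q(\omega)}\,P_\omega\,d\omega, \qquad P_\omega = \frac{2\omega}{\pi m_-(\omega)}\,\xi_\omega\xi_\omega^T,
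$$
and $\xi_\omega = D_-^{1/2}(D_-^2+\omega^2)^{-1}u$. Moreover,
\begin{equation}\label{e.P}
\tr P_\omega \le \frac1{\pi\omega}, \qquad 0 \le K \le \frac{Q}{1+Q}.
\end{equation}
\end{theorem}

\begin{proof}
Write $A = B^TB$, $D=D_-$, and $N_\pm = m_\pm/\omega$. We have $B^TG = A^{1/2}$, and $B^T$ is block lower triangular. Hence
\begin{equation}\label{e.sqrt}
\M = \det (A^{1/2})_{--}/\det D ,
\end{equation}
which is the formula used in \cite{CHM}. The diagonal blocks of $A$ are $D^2$ and $D_+^2+|u|^2vv^T$, and the upper right block is $wv^T$ with $w=Du$. Taking a Schur complement,
$$
\big((A+\omega^2)^{-1}\big)_{--} = (D^2+\omega^2-\kappa\, ww^T)^{-1}, \qquad \kappa = \frac{N_+}{1+|u|^2N_+}.
$$
Put $g = \langle w,(D^2+\omega^2)^{-1}w\rangle = |u|^2-\omega^2N_-$. Then $\kappa/(1-\kappa g) = N_+/(1+q)$, and the rank-one inversion formula gives
$$
\big((A+\omega^2)^{-1}\big)_{--} = (D^2+\omega^2)^{-1} + \frac{N_+}{1+q}\,D^{1/2}\xi_\omega\xi_\omega^TD^{1/2}.
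$$
Insert this into $A^{1/2} = \frac2\pi\int_0^\infty\big(1-\omega^2(A+\omega^2)^{-1}\big)\,d\omega$ and use $\omega^2N_+ = q/N_-$. The result is $(A^{1/2})_{--} = D^{1/2}(1-K)D^{1/2}$, which proves the formula.

Since $t/(t^2+\omega^2)\le 1/(2\omega)$, we have $|\xi_\omega|^2 \le N_-/(2\omega)$. This is the trace bound. The vector $\phi = D^{-1/2}u$ has positive entries and satisfies
$$
\langle\xi_\omega,\phi\rangle = N_-, \qquad \frac2\pi\int_0^\infty\xi_\omega\,d\omega = \phi .
$$
So $\int_0^\infty P_\omega\,d\omega$ fixes $\phi$. This matrix is symmetric with positive entries, and hence has norm $1$ by the Perron--Frobenius theorem. The bound on $K$ follows.
\end{proof}

\begin{coro}\label{c.compare}
Let $\tilde\nu_\pm$ be a second pair of measures, and let $\tilde m_\pm$ and $\tilde\M$ be the associated quantities.
\begin{enumerate}
\item[{\rm (a)}] $\M(\nu_-,\nu_+) = \M(\nu_+,\nu_-) = \M(\lambda\nu_-,\lambda^{-1}\nu_+)$ for all $\lambda>0$.
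\item[{\rm (b)}] If $\tilde m_\pm\le m_\pm$ on $(0,\infty)$, then $\M\le\tilde\M$.
\item[{\rm (c)}] If $m_\pm$ and $\tilde m_\pm$ are all bounded by $\Gamma$, then
$$
|\log\M-\log\tilde\M| \le \frac{1+\Gamma^2}{\pi}\int_0^\infty\big(m_-|m_+-\tilde m_+| + \tilde m_+|m_--\tilde m_-|\big)\frac{d\omega}{\omega}.
$$
\item[{\rm (d)}] $\M^2\le(1+Q)^{-1}$.
\end{enumerate}
\end{coro}

\begin{proof}
(a) The rescaling does not change $B$. Exchanging the measures amounts to transposing $B$ and exchanging its blocks. It replaces $\det G_{--}$ by the complementary minor of $G$, and the two agree because $G$ is orthogonal with determinant $1$.

(b), (c) First replace $\nu_+$ by $\tilde\nu_+$. The matrices $P_\omega$ stay the same, so $K$ changes to some $K'$ only through the weight. In case (b) we have $K'\le K<1$, and so $\det(1-K)\le\det(1-K')$. In case (c), \eqref{e.P} bounds the trace norm of $K-K'$ by
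$$
\frac1\pi\int_0^\infty m_-|m_+-\tilde m_+|\,\frac{d\omega}\omega .
$$
It also gives $\|(1-X)^{-1}\|\le1+\Gamma^2$ for all $X$ on the segment from $K$ to $K'$. We integrate the derivative of $\log\det(1-X)$ along this segment. By (a), the same argument then lets us replace $\nu_-$ by $\tilde\nu_-$.

(d) Fix $\omega_0>0$. For $\nu=\nu_\pm$, the Cauchy--Schwarz inequality gives
$$
\int\frac{d\nu}{t^2+\omega^2} \ge \Big(\int\frac{d\nu}{t^2+\omega_0^2}\Big)^2\Big/\int\frac{t^2+\omega^2}{(t^2+\omega_0^2)^2}\,d\nu ,
$$
with equality at $\omega=\omega_0$. The right-hand side has the form $\alpha/(t_0^2+\omega^2)$ with $\alpha,t_0>0$. Thus there are measures $\tilde\nu_\pm = \alpha_\pm\delta_{t_\pm}$ with $\tilde m_\pm\le m_\pm$ and equality at $\omega_0$. For these, $B$ is a $2\times2$ matrix, and one finds $\tilde\M^{-2} = 1+\alpha_-\alpha_+/(t_-+t_+)^2$. Since
\begin{equation}\label{e.cs}
\frac{\omega^2}{(t^2+\omega^2)(t'^2+\omega^2)} \le \frac1{(t+t')^2},
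\end{equation}
we get $\tilde\M^{-2}\ge1+q(\omega_0)$. Now apply (b).
\end{proof}

\begin{theorem}\label{t.resistance}
We have $\exp(-\frac12\Res(1+\Res)) \le \M \le (4/\Res)^{1/3}$.
\end{theorem}

\begin{proof}
Let $I = \iint(t+t')^{-2}\,d\nu_-(t)\,d\nu_+(t')$. Then $\Res/2\le I\le\Res$, and $Q\le I$ by \eqref{e.cs}. Differentiating the identity
$$
\frac2\pi\int_0^\infty\frac{\omega^2\,d\omega}{(t^2+\omega^2)(t'^2+\omega^2)} = \frac1{t+t'}
$$
in $t$, we find $\int_0^\infty q(\omega)\tr P_\omega\,d\omega = I/2$. Therefore
$$
\frac{\Res}{4(1+Q)} \le \tr K \le \frac{\Res}2 .
$$
By \eqref{e.P} and the inequality $-\log(1-x)\le x/(1-x)$, we have $-\log\M\le(1+Q)\tr K$. This gives the lower bound. On the other hand, $\M\le e^{-\tr K}\le4(1+Q)/\Res$. Multiplying this by Corollary~\ref{c.compare}(d) gives $\M^3\le4/\Res$.
\end{proof}

Theorem~\ref{t.criterion} follows from Theorem~\ref{t.resistance} and Lemma~\ref{l.fermion}, because $\Res_j^{a,b}$ increases to $\Res_j$ as the interval exhausts $\Z$.

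We now pass to the zig-zag model. Let $\B$ be the matrix in \eqref{e.bidiag} on $\{0,1,2,\dots\}$, with the couplings \eqref{e.zigzag}, and let $\mathcal J = \B^T\B$. Consider the half-plane with plus spins on column $0$ and at infinity. By \cite[Theorem~1.1]{CHM}, its magnetization in column $2m$ is
$$
\det\big((\mathcal J^{1/2})_{kl}\big)_{0\le k,l<m}\big/(J_0\cdots J_{m-1}).
$$
The argument for \eqref{e.sqrt} gives the same expression for $M_m^{0,b}$, with $\mathcal J$ replaced by its truncation to $[0,b)$. The truncations converge strongly, so the half-plane magnetization is $M_m^{0,\infty} = \lim_{b\to\infty}M_m^{0,b}$. Letting the boundary column recede identifies $M_j$ with the magnetization of the plus state in the plane, as claimed in Section~\ref{s.intro}.

The question in \cite{CHM} is posed in terms of the spectral measure $\nu_{\mathcal J}$ of $\mathcal J$ at the first basis vector. Let $\varphi_k$ be its orthonormal polynomials and $a_k = J_{k-1}h_k$ its off-diagonal recurrence coefficients.

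\begin{coro}\label{c.chm}
Let $\Res_m^{0,\infty}$ be the resistance from $(m-1,m)$ to infinity, with the line $i=-1$ grounded, in the network on $\{-1\le i<m\le k\}$ defined by
$$
s_k = \varphi_k(0)^2, \qquad 1/r_k = a_{k+1}|\varphi_k(0)\varphi_{k+1}(0)| .
$$
Along any subsequence, $M_m^{0,\infty}\to0$ if and only if $\Res_m^{0,\infty}\to\infty$. In particular, $\liminf M_m^{0,\infty}=0$ if and only if $\limsup\Res_m^{0,\infty}=\infty$.
\end{coro}

\begin{proof}
With $s_k$ as in \eqref{e.sr}, the sequence $\sqrt{s_k}$ is annihilated by $\B$, hence by $\mathcal J$, and it starts with $1$. So $\sqrt{s_k} = |\varphi_k(0)|$. Also $r_k^{-1/2} = J_k\sqrt{s_k} = h_{k+1}\sqrt{s_{k+1}}$. The stated formulas therefore agree with \eqref{e.sr}. Apply Theorem~\ref{t.resistance} and let $b\to\infty$.
\end{proof}

\begin{remark}
The criterion detects very small changes of the critical homogeneous chain. Let $h_j=1$ and $\log J_j = \gamma/(|j|\log|j|)$ for $|j|\ge2$, with $\gamma\ge0$. The conductances at $(i,k)$ are comparable to $(\log(2+|i|)\log(2+k))^{2\gamma}$. The Nash-Williams inequality and a radial flow in the sector $|i|/2\le k\le2|i|$ show that $M_0>0$ exactly when $\sum_n n^{-1}(\log n)^{-4\gamma}<\infty$, that is, when $\gamma>1/4$.
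\end{remark}

\section{An Application to Aperiodic Layers}\label{s.aperiodic}

We first prove a quantitative form of Theorem~\ref{t.luck}, which also covers finite chains at the critical point.

\begin{theorem}\label{t.eighth}
Suppose that $s_j,r_j,\bar s,\bar r\in[\Lambda^{-1},\Lambda]$. Suppose also that the averages of $s_j$ and $r_j$ over any $L$ consecutive indices are within $\eta(L)$ of $\bar s$ and $\bar r$. Let $0\le\varepsilon\le1$, $n\ge1$, and $\delta=\varepsilon+1/n$. Then, for every $j$,
$$
\Big|\log M_j^{j-n,j+n}(\varepsilon)-\frac18\log\delta\Big| \le C\Big(1+\sum_{1\le L\le1+1/\delta}\frac{\eta(L)}L\Big),
$$
where $C$ depends only on $\Lambda$.
\end{theorem}

\begin{proof}
Let $\nu_\pm$ be given by Lemma~\ref{l.fermion}. Theorem~\ref{t.cone} applies to $m_+$ with $x_* = \sqrt{\bar r/\bar s}$. It applies to $m_-$ with the roles of $s$ and $r$ exchanged, and hence with $1/x_*$. By Corollary~\ref{c.compare}(a), we may replace $\nu_+$ by $\nu_+/x_*$ and $\nu_-$ by $x_*\nu_-$. After this, taking $L=\lceil\omega^{-1/2}\rceil$ in \eqref{e.fine}, we have
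\begin{equation}\label{e.both}
\begin{aligned}
m_\pm(\omega) &\le C\min\{1,\ \omega/\delta,\ 1/\omega\} && (\omega>0),\\
|m_\pm(\omega)-1| &\le C\big(\eta(\lceil\omega^{-1/2}\rceil)+\sqrt\omega+\delta/\omega\big) && (0<\omega\le1).
\end{aligned}
\end{equation}

Let $\tilde\nu_\pm$ belong to the site $0$ of the homogeneous chain with $J=e^\delta$ and $h=1$ on $[-n',n']$, where $n'\ge1/\delta$. Theorem~\ref{t.cone}, with $s=r=1$ and with $\delta$ in place of $\varepsilon$, shows that $\tilde m_\pm$ obey \eqref{e.both} with $\eta=0$.

Now use Corollary~\ref{c.compare}(c). By the first line of \eqref{e.both}, the ranges $\omega<\delta$ and $\omega>1$ contribute $O(1)$ to the integral. By the second line, the range $\delta\le\omega\le1$ contributes at most
$$
C+C\int_{\min\{\delta,1\}}^1\eta(\lceil\omega^{-1/2}\rceil)\,\frac{d\omega}\omega \le C+4C\sum_{1\le L\le1+1/\delta}\frac{\eta(L)}L .
$$
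These bounds do not depend on $n'$. As $n'\to\infty$, $\tilde\M$ tends to $(1-e^{-2\delta})^{1/8}$ by \eqref{e.yang}. This is comparable to $\delta^{1/8}$, since $\delta\le2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.luck}]
The sums of $\log(J_j/h_{j+1})$ are bounded as well. By the Gottschalk--Hedlund theorem \cite{GH}, $s_j$ is then a positive continuous function sampled along the orbit, and so is $r_j$. Unique ergodicity gives $\eta(L)\to0$. The error in Theorem~\ref{t.eighth} is therefore $o(\log(1/\delta))$. Letting $n\to\infty$ proves the assertion for $\varepsilon>0$ and shows that $M_j(0)=0$. Monotonicity gives $M_j(\varepsilon)=0$ for $\varepsilon<0$.

For the sharper bounds it suffices to check that $\sum\eta(L)/L<\infty$.

\emph{Sturmian chains.} Here $h_j=1$ and $\log J_j = \lambda(\chi_{[1-\alpha,1)}(\{\vartheta+j\alpha\})-\alpha)$, where $\alpha$ is irrational, $\lambda$ is any real number, and braces denote fractional parts. Then
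$$
s_j = 1/r_{j-1} = \exp\big(2\lambda(\{\vartheta\}-\{\vartheta+j\alpha\})\big).
$$
These are functions of bounded variation sampled along a rotation. Koksma's inequality \cite{KN} bounds $\eta(L)$ by a multiple of the discrepancy, which decays like a power when $\alpha$ is Diophantine. The Fibonacci chain is the case $\alpha=(\sqrt5-1)/2$.

\emph{The Thue--Morse chain.} Here $h_j=1$ and $\log J_j = \lambda t_j$, with $t$ in the Thue--Morse subshift on $\{\pm1\}$. The sequence $t$ splits into blocks $\pm(1,-1)$ whose signs again form a sequence in this subshift. So $s_j$ takes one fixed value at the start of each block, and $e^{\pm2\lambda}$ times that value in the middle. The signs have bounded partial sums, and so $\eta(L)=O(1/L)$.

\emph{Smooth quasi-periodic chains.} Over a Diophantine rotation of a torus, every $C^\infty$ function of mean zero is the coboundary of a $C^\infty$ function. Hence $s_j$ and $r_j$ are smooth functions sampled along the rotation. A second use of the same fact gives $\eta(L)=O(1/L)$.
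\end{proof}

The first part of Theorem~\ref{t.luck} applies to every primitive substitution whose subleading eigenvalues lie in the open unit disk, with couplings determined by the letters and normalized so that $\log(J/h)$ has mean zero. Indeed, such substitutions have bounded discrepancy \cite{A04}. The classical model is handled in the same way.

\begin{coro}
Let the couplings $E_l$ of the zig-zag model be bounded and bounded away from zero. Suppose that, at $\beta=\beta_c$, the sequences \eqref{e.zigzag} satisfy the hypotheses of Theorem~\ref{t.eighth} with $\eta(L)\to0$. Then the plus state has magnetization $(\beta-\beta_c)^{1/8+o(1)}$ as $\beta\downarrow\beta_c$, uniformly over the even columns. If $\sum\eta(L)/L<\infty$, the magnetization is comparable to $(\beta-\beta_c)^{1/8}$.
\end{coro}

\begin{proof}
Let $\varepsilon=\beta-\beta_c>0$ be small. Passing from $\beta_c$ to $\beta$ multiplies each $J_j$ by a factor in $[e^{c\varepsilon},e^{C\varepsilon}]$ and each $h_j$ by a factor in $[e^{-C\varepsilon},1]$. The magnetization is monotone in the couplings and unchanged by a common rescaling. So it lies between $M_j(c\varepsilon)$ and $M_j(2C\varepsilon)$, computed from the couplings at $\beta_c$.
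\end{proof}

\begin{remark}
For the zig-zag model, $s_j$ is $\prod_{l=1}^{2j}\sinh^2 2\beta E_l$ times $\sin^2\theta_1/\sin^2\theta_{2j+1}$. So for Fibonacci layers, with $\beta_c$ chosen to make the mean of $\log\sinh2\beta_cE_l$ vanish, the Sturmian argument above gives $\sum\eta(L)/L<\infty$. Shifting the labels treats the odd columns. We also note that boundedness of $s_j$ and $r_j$ alone is not enough in Theorem~\ref{t.eighth}. A single defect in the homogeneous chain produces different averages on its two sides, and it is known to change the local exponent \cite{MP80}.
\end{remark}

Next we consider large fluctuations. They are measured by
$$
\Delta(L) = \tfrac12\sup\{\log(s_l/s_k) : 0\le k-l\le L\}.
$$

\begin{theorem}\label{t.large}
Suppose that $J_j,h_j\in[\Lambda^{-1},\Lambda]$. There is $C=C(\Lambda)$ such that, for all $L=2^t$ with $t\in\{1,2,\dots\}$,
$$
\inf_jM_j(1/L) \le CL\,e^{-\Delta(L)/t}.
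$$
In particular, if $\Delta(L)/(\log L)^2$ is unbounded, then no bound $M_j(\varepsilon)\ge c\,\varepsilon^\gamma$ holds for all $j$ and all small $\varepsilon>0$.
\end{theorem}

\begin{proof}
Let $M_*$ be the infimum; we may assume that it is positive. Absorb the factor $e^{1/L}$ into $J$, and let $s$, $r$, $\Delta$ refer to the new couplings. This lowers $\Delta(L)$ by at most $1$.

Let $1\le p\le t$ and $0<k-l\le2^p$. Put $j=l+\lceil(k-l)/2\rceil$, and take $a<l$, $b>k$. Iterating \eqref{e.mobius} in \eqref{e.weyl}, we get
$$
\frac1{m_+}\le\omega\sum_{i=j}^ks_i+\frac1{\omega r_k}, \qquad \frac1{m_-}\le\omega\sum_{i=l}^{j-1}r_i+\frac1{\omega s_l}.
$$
Write $\Delta'=\Delta(2^{p-1})$. In the first sum $s_i\le e^{2\Delta'}s_k$, and in the second $r_i\le Ce^{2\Delta'}/s_l$. At $\omega=e^{-\Delta'}$ we therefore have $1/q\le CL^2e^{2\Delta'}s_k/s_l$. On the other hand, $q\le M_*^{-2}$ by Corollary~\ref{c.compare}(d). Hence
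$$
\Delta(2^p)\le\Delta(2^{p-1})+\log(CL/M_*).
$$
Summing over $p$ and using $\Delta(1)\le C$ completes the proof.
\end{proof}

We end with the discontinuous transition. The idea is to let $\log s_j$ climb slowly and fall quickly on every scale, each fall being only a fraction of the preceding climb.

\begin{proof}[Proof of Theorem~\ref{t.jump}]
Let $n_k=(k+1)^2$, $\ell_0=1$, and $\ell_k=n_1\cdots n_k$. Let $\Omega=\prod_{k\ge1}\{0,\dots,n_k-1\}$ be the odometer, in which addition is performed with carries. Define
$$
f_k(x) = 1-\sum_{i=1}^k\frac{n_i}4\Big(\frac34\Big)^{i-1}\chi_{\{x_i=n_i-1\}} .
$$
These functions converge uniformly to a function $f$. For $\lambda>0$ and $x\in\Omega$, put $\log J_j=\lambda f(x+j)$. This sequence is limit-periodic, and it is close to $0$ when $\lambda$ is small.

The mean of $f_k$ is $(3/4)^k$, so $f$ has mean zero. By unique ergodicity, for $\varepsilon<0$ the conductances at $(i,k)$ decay exponentially in $k-i$. They are summable, the network is recurrent, and $M_j(\varepsilon)=0$ by Theorem~\ref{t.criterion}.

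The sequence $f_k(x+j)$ has period $\ell_k$, and its sum over a period is $H_k=(3/4)^k\ell_k$. Note that $H_k=\frac34n_kH_{k-1}\ge3H_{k-1}$. The nonnegative function $f_{k-1}-f_k$ has sum $\frac14n_kH_{k-1}=H_k/3$ over a period of $f_k$. We claim that
\begin{equation}\label{e.dip}
\text{the sum of $f_k(x+j)$ over any interval is at least $-H_k/2$.}
\end{equation}
This is clear for $k=0$. For $k\ge1$, we may discard full periods and assume that the interval is shorter than $\ell_k$. By induction, the sum is then at least $-H_{k-1}/2-H_k/3\ge-H_k/2$.

Let $\Omega_0$ be the set of $x$ with $x_k\ne n_k-1$ for all $k$. Its Haar measure is $\prod_k(1-1/n_k)=1/2$. Fix $x\in\Omega_0$. Let $I_k$ be the interval of the $\ell_k$ integers $j$ for which $x+j$ and $x$ have the same digits beyond the $k$th. On $I_k$ we have $f=f_k$. This interval consists of $n_k$ blocks of length $\ell_{k-1}$. One of them, not the last, is $I_{k-1}$, and $f=f_{k-1}$ on all but the last.

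Grow $I_{k-1}$ into $I_k$ one point at a time, first to the left and then to the right. Every intermediate interval $I$ satisfies
$$
\sum_{j\in I}f(x+j)\ge H_{k-1}/2 .
$$
Indeed, if $I$ misses the last block, it consists of a full period of $f_{k-1}$ and one further interval, and \eqref{e.dip} applies. If $I$ meets the last block, it contains all the others, and the sum is at least $(n_k-\frac32-\frac14n_k)H_{k-1}\ge H_{k-1}$.

Identify the interval $\{i+1,\dots,i'\}$ with the vertex $(i,i')$ of the network for the site $0$. The conductances at this vertex are comparable to $\prod_{i<j\le i'}J_j^2$. Our intervals thus form a path from the corner to infinity, and Rayleigh monotonicity gives
$$
\Res_0\le C\sum_{k\ge1}\ell_k\,e^{-\lambda H_{k-1}}<\infty .
$$
The bound does not depend on $x\in\Omega_0$. By Theorem~\ref{t.criterion} and translation, $M_j(0)\ge c>0$ whenever $x+j\in\Omega_0$. For Haar almost every $x\in\Omega$, the set of such $j$ has density $1/2$.
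\end{proof}

\end{document}
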